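\documentclass[12pt,leqno]{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newcommand{\eps}{\varepsilon}
\newcommand{\al}{\alpha}
\newcommand{\R}{{\bf R}}
\newcommand{\cE}{\mathcal E}
\newcommand{\cD}{\mathcal D}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\pf}{\noindent{\bf Proof:} }
\newcommand{\qed}{\hfill$\square$\bigskip}

\begin{document}

\title{The derivative of intersection local time and the dynamics of the Edwards polymer in $\R^2$ and $\R^3$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The force which an Edwards polymer exerts on itself is the derivative of its intersection local time. This derivative does not exist in two or three dimensions. We prove that the stationary Langevin equation driven by the mollified force nevertheless converges in law, for every coupling constant and with no counterterm. The limit is an ergodic Markov process, independent of the mollifier, which solves the unmollified equation. The proof shows that Westwater's singular polymer measure is the image, under a bi-Lipschitz diffeomorphism, of a measure equivalent to Wiener measure.
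\end{abstract}

\section{Introduction}

Fix $d\in\{2,3\}$ and an even probability density $f$ in the Schwartz class of $\R^d$, and put $f_\eps(x)=\eps^{-d/2}f(x/\sqrt\eps)$. For a curve $X:[0,1]\to\R^d$ define
\begin{align}
\al_\eps(X)&=\int_0^1\!\!\int_0^s f_\eps(X(s)-X(r))\,dr\,ds,\\
\al_\eps'(X)(s)&=\int_0^1\nabla f_\eps(X(s)-X(r))\,dr .
\end{align}
For a Brownian path, $\al_\eps$ approximates the {\it intersection local time} (ILT). The function $\al'_\eps$ is the gradient of $\al_\eps$ in $L^2[0,1]$. Neither changes when $X$ is translated, so we work in the Hilbert space $H$ of those $X\in L^2([0,1];\R^d)$ which have mean zero. Its norm is written $|\cdot|$. Let $\mu$ be the law on $H$ of $B-\int_0^1B$, where $B$ is a Brownian motion. The polymer model of Edwards \cite{Ed}, with coupling constant $g>0$, is
\begin{equation}
\nu_\eps(dX)=\frac{e^{-g\al_\eps(X)}}{\mu(e^{-g\al_\eps})}\,\mu(dX).
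\end{equation}

In the plane, Varadhan \cite{Va} removed the cutoff by subtracting the mean of the ILT. The resulting polymer measure is equivalent to $\mu$. In three dimensions subtraction is not enough: Yor \cite{Yor} showed that the centered ILT has Gaussian fluctuations of size $\sqrt{\log(1/\eps)}$. Westwater \cite{We1,We3} constructed a polymer measure in spite of this, and Bolthausen \cite{Bo} found a simpler construction. Westwater's measure is singular with respect to $\mu$. In either dimension we write $\nu$ for the polymer measure. It is the limit of the measures $\nu^{(n)}$ in which the unmollified ILT is counted only between different dyadic intervals of length $2^{-n}$.

The motion of such a polymer is described by the Rouse equation with excluded volume (see \cite{DE}),
\begin{equation}\label{spde}
dX^\eps_t=\Delta X^\eps_t\,dt-g\,\al'_\eps(X^\eps_t)\,dt+\sqrt2\,dW_t .
\end{equation}
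Here $\Delta=\partial_s^2$ with Neumann boundary conditions, and $W$ is a cylindrical Wiener process on $H$. (The center of mass, which we have removed, is an independent Brownian motion.) After a change of scale, (\ref{spde}) describes a chain of length $N=1/\eps$ with pair potential $gN^{(d-4)/2}f$, observed at times of order $N^2$.

For fixed $\eps$ the nonlinearity is bounded and Lipschitz, and the following facts are classical \cite{Fu,DZ}. The equation has a unique solution, which is reversible for $\nu_\eps$. Its Dirichlet form is the closure of $\int|\nabla\phi|^2d\nu_\eps$ on $C_b^1$, the bounded functions on $H$ with bounded continuous gradient. We always let $X^\eps$ denote the stationary solution.

The obstacle to letting $\eps\to0$ is the force. Rosen \cite{Ro2} proved that the derivative of ILT exists in one dimension. Markowsky \cite{Ma} proved that already in the plane it diverges, and that a Brownian motion appears when it is divided by $\log(1/\eps)$. In the same spirit, the planar ILT has no Malliavin derivative \cite{AHZ}. Diffusions with invariant measure $\nu$ have been obtained from the abstract theory of Dirichlet forms, by Albeverio, Hu, R\"ockner and Zhou \cite{AHRZ} for $d=2$ and by Albeverio, Kusuoka, Liang and Nakashima \cite{AKLN} for $d=3$. As far as we know, no regularized equation has been shown to converge, and no such diffusion has been shown to solve an equation. (The self-repelling polymer of \cite{CG,GG}, where the same force drives the tip of a growing path, is a different model.) Our main result is

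\begin{theorem}\label{main}
Let $d\in\{2,3\}$ and $g>0$. The form $\int|\nabla\phi|^2d\nu$ on $C^1_b$ is closable in $L^2(\nu)$. As $\eps\to0$, $X^\eps$ converges in law in $C([0,\infty)\times[0,1];\R^d)$ to the stationary Markov process $X$ whose Dirichlet form is the closure. This process is reversible and ergodic, and its law does not depend on $f$.
\end{theorem}

The limit solves the equation with the true ILT. Call $h\in H$ a {\it test function} if it is $C^2$ and $h'(0)=h'(1)=0$. Although $\al_\eps$ diverges, we will see that for $0<\eta\le1$ the difference $\al_\eps(X+\eta h)-\al_\eps(X-\eta h)$ has a limit in $L^2(\nu)$, independent of $f$. We denote it by $\al(X+\eta h)-\al(X-\eta h)$.

\begin{theorem}\label{force}
For each test function $h$ the limit
\begin{equation}\label{A}
A_t(h)=\lim_{\eta\to0}\int_0^t\frac{\al(X_u+\eta h)-\al(X_u-\eta h)}{2\eta}\,du
\end{equation}
exists in $L^2$. There is a cylindrical Wiener process $W$ in the filtration of $X$ such that
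\begin{equation}\label{limeq}
\ip{X_t-X_0}{h}=\int_0^t\ip{X_u}{\Delta h}\,du-gA_t(h)+\sqrt2\,W_t(h).
\end{equation}
Moreover, $\int_0^t\ip{\al'_\eps(X_u^\eps)}{h}\,du$ converges in law to $A_t(h)$, jointly with $X^\eps$.
\end{theorem}

Thus the derivative of ILT, once integrated along the motion, needs no renormalization. Both theorems rest on the following description of $\nu$. Its proof does not use the earlier constructions.

\begin{theorem}\label{map}
The measures $\nu_\eps$ and $\nu^{(n)}$ converge weakly to the same limit $\nu$. This limit is the image of a probability measure $m$, equivalent to $\mu$, under a $C^1$ diffeomorphism $T$ of $H$. Both $T$ and $T^{-1}$ are Lipschitz, and $TY-Y$ is bounded in $C^{3/4}[0,1]$ uniformly in $Y\in H$.
\end{theorem}

Remark: The results concern the law of the process in equilibrium. We do not prove pathwise uniqueness for (\ref{limeq}), or a spectral gap.

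Section 2 describes the method and fixes notation. Sections 3 and 4 treat intersections between distant and nearby parts of the curve. Theorems \ref{map}, \ref{main} and \ref{force} are then proved in Sections 5, 6 and 7 respectively.

\section{Outline of the proof}

Put $\eps=e^{-\tau}$. From now on we index everything by $\tau\ge0$, writing $\al_\tau$, $\nu_\tau$, $X^\tau$. When $d=3$, the derivative $\beta_\tau=\partial_\tau\al_\tau$ has fluctuations of order one for every $\tau$, so the densities of the $\nu_\tau$ do not converge. These fluctuations, however, are sums of very many small contributions from short loops. They can be produced by the Jacobian of a map which moves each piece of the curve very slightly. We construct a vector field which does this, and whose Lipschitz constant is exponentially small in $\tau$. Its flow converges, and in the new coordinates the densities converge too. Since the flow also controls the metric of $H$, we can then pass to the limit in the Dirichlet forms.

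Deforming a measure by a flow is Moser's method \cite{Moser}, which L\"uscher \cite{Lu} used in field theory. A related description of the singular $\Phi^4_3$ measure, by means of a random shift, is due to Barashkov and Gubinelli \cite{BG}.

Let $D=\{0\le r<s\le1\}$. For $\ell=2^{-j}$, $j\ge1$, the {\it squares of side $\ell$} are the $1/(2\ell)$ sets $J\times J'$, where $J$ and $J'$ are the left and right halves of a dyadic interval of length $2\ell$. The squares tile $D$. For dyadic $\delta\le1$, those of side less than $\delta$ fill the set
\[
N_\delta=\bigcup_I D_I,\qquad D_I=D\cap I^2,
\]
where $I$ runs over the dyadic intervals of length $\delta$. We let
\[
\ell_0\le\delta\le\delta'\quad\text{be the smallest dyadic numbers not less than}\quad \eps,\ \eps^{31/32},\ \eps^{3/4}.
\]

In order to compare different regularizations we allow
\begin{equation}\label{family}
\al_\tau(X)=\int_Dw_\tau(r,s)\,U_\tau(X(s)-X(r))\,dr\,ds,\qquad U_\tau=(f^\tau)_\eps .
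\end{equation}
Here $f^\tau$ is an even probability density and $0\le w_\tau\le1$. We assume that $f^\tau$ and $w_\tau$ are $C^1$ functions of $\tau$, bounded and with bounded derivatives, in the Schwartz space and in the supremum norm respectively. We also assume that $\partial_\tau w_\tau=0$ outside $N_{\ell_0}$. The basic example is $f^\tau=f$, $w_\tau=1$. Constants $C$ may change from line to line. They do not depend on $\tau$, and they depend on the family only through the bounds just assumed.

The kernel of $\beta_\tau$ is $b(r,s,x)=\partial_\tau(w_\tau(r,s)U_\tau(x))$. Since $\partial_\tau U_\tau$ is even and has integral zero, in both dimensions we have
\begin{gather}
\|\nabla^jU_\tau\|_\infty+\|\nabla_x^jb\|_\infty\le C\eps^{-(3+j)/2},\qquad 0\le j\le3,\label{sup}\\
|\hat b(r,s,k)|\le C\big(\eps|k|^2+1_{N_{\ell_0}}(r,s)\big)(1+\eps|k|^2)^{-5},\label{four}
\end{gather}
where the hat is the Fourier transform in $x$. The short loops are collected in
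\[
F_\tau(X)=\int_{N_\delta}b(r,s,X(s)-X(r))\,dr\,ds .
\]

We write $G\prec y$ if $\|G\|_{L^p(\mu)}\le Cp^Cy$ for all $p\ge2$. Suppose that $G_1,\dots,G_n$ can be divided into a bounded number of independent families. The Marcinkiewicz--Zygmund inequality then shows that
\begin{equation}\label{MZ}
G_i\prec y\ \text{ for all }i\quad\Longrightarrow\quad\sum_i(G_i-\mu(G_i))\prec\sqrt n\,y .
\end{equation}
Under $\mu$, integrals over different squares of the same side are independent, as are integrals over the different triangles $D_I$ of $N_\delta$.

\section{Distant intersections}

The first lemma is proved by Rosen's Fourier method \cite{Ro1}.

\begin{lemma}\label{mom}
Let $0\le\theta<1/4$ and let $Q$ be a square of side $\ell$. Let $U(r,s,x)$ be real, bounded and measurable, and continuous and integrable in $x$. If $|\hat U(r,s,k)|\le a|k|^{2\theta}$, then
\[
\int_QU(r,s,X(s)-X(r))\,dr\,ds\prec a\,\ell^{1/2-\theta}.
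\]
\end{lemma}

\pf By mollifying we may assume that $\hat U$ decays rapidly. Seen from the common endpoint of $J$ and $J'$, the two pieces of the path are independent Brownian motions. By scaling and Fourier inversion, for even $n$ the $n$-th moment is at most
\[
(Ca\ell^{2-d/2-\theta})^n\int\Phi(k)^2\prod_{j=1}^n|k_j|^{2\theta}\,dk,\qquad
\Phi(k)=\int_{[0,1]^n}E\,e^{i\sum k_j\cdot B_{t_j}}\,dt .
\]
Here we used that the last expectation is positive. Write $\Phi=\sum_\pi\Phi_\pi$ according to the order of the $t_j$, so that $\Phi^2\le n!\sum_\pi\Phi_\pi^2$. With $u_j=k_{\pi(j)}+\dots+k_{\pi(n)}$ we have
\[
\Phi_\pi\le C^n\prod_j(1+|u_j|)^{-2},\qquad \prod_j|k_j|\le\prod_j(1+|u_j|)^2 .
\]
The integral is therefore at most $(n!)^2\big(C\int(1+|u|)^{4\theta-4}du\big)^n$, and $4-4\theta>d$. Finally $2-d/2\ge1/2$. \qed

Apply the lemma to $b$ with $\theta=1/5$. By (\ref{four}) and (\ref{MZ}), the centered contribution to $\beta_\tau$ of all squares of a given side $\ell\ge\ell_0$ is $\prec(\eps/\ell)^{1/5}$. The contribution of $N_{\ell_0}$ is a sum of $1/\ell_0$ independent terms bounded by $C\eps^{1/2}$. Summing over $\ell\ge\delta$ and over $\ell<\delta$ gives
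\begin{equation}\label{far}
\beta_\tau-F_\tau-\mu(\beta_\tau-F_\tau)\prec\eps^{1/160},\qquad {\rm Var}_\mu(F_\tau)\le C .
\end{equation}
Next apply the lemma with $\theta=0$ to $|\nabla U_\tau|$, whose integral is at most $C\eps^{-1/2}$. This gives
\begin{equation}\label{fargrad}
\int_{D\setminus N_{\delta'}}|\nabla U_\tau(X(s)-X(r))|\,dr\,ds\prec\eps^{-1/2}\sum_{\ell\ge\delta'}\ell^{-1/2}\le C\eps^{-7/8}.
\end{equation}

We also need a rough comparison of $\nu_\tau$ with $\mu$. The use of H\"older's inequality across dyadic levels follows Le Gall \cite{LG}.

\begin{lemma}\label{dens}
$\|d\nu_\tau/d\mu\|_{L^2(\mu)}\le\exp(C(1+\tau)^2)$.
\end{lemma}

\pf By Jensen's inequality the density is at most $e^{-g(\al_\tau-\mu(\al_\tau))}$. Split $\al_\tau$ into $n\le C(1+\tau)$ parts, one for each side $\ell\ge\ell_0$ and one for $N_{\ell_0}$. By Lemma \ref{mom} and (\ref{sup}), each part is a sum of independent nonnegative variables whose second moments add up to at most $C$. For $G\ge0$ and $\lambda\ge0$ we have $Ee^{-\lambda(G-EG)}\le e^{\lambda^2EG^2/2}$. Take $\lambda=2gn$ and use H\"older's inequality with $n$ factors. \qed

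\section{Nearby intersections}

We now write $F_\tau$ as a Gaussian divergence, up to an error which is nearly constant. The Fr\'echet derivative of a map $Z:H\to H$ is denoted by $dZ$, and $\|dZ\|$ is its operator norm.

\begin{proposition}\label{key}
There are a $C^1$ map $Z_\tau:H\to H$ and a function $\bar F_\tau\in C_b^1$, piecewise continuous in $\tau$, with the following properties.

(a) $\mu(\phi\,(F_\tau-\bar F_\tau))=\mu(\ip{\nabla\phi}{Z_\tau})$ for all $\phi\in C_b^1$.

(b) $\|Z_\tau(X)\|_{C^{3/4}}+\|dZ_\tau(X)\|\le C\eps^{1/8}$ for all $X\in H$.

(c) The function $q_\tau=\beta_\tau-F_\tau+\bar F_\tau-g\ip{\nabla\al_\tau}{Z_\tau}$ is in $C_b^1$, with $|q_\tau|+|\nabla q_\tau|\le Ce^{C\tau}$, and
\[
q_\tau-\mu(q_\tau)\prec\eps^{1/160}.
\]

(d) $\mu(e^{\lambda(F_\tau-\bar F_\tau)})\le e^{C\lambda^2}$ for $|\lambda|\le2g(1+\tau)^2$.
\end{proposition}

\pf We drop the index $\tau$. Extend each $X\in H$ to an even function of period 2, and let $MX(s)$ be its average over $[s-\delta,s+\delta]$. The contraction $M$ and the covariance $\Gamma=(-\Delta)^{-1}$ of $\mu$ are both diagonal in the cosine basis. The operator $K=(1-M)\Gamma$ is convolution with $(\delta-|s|)_+^2/(4\delta)$, as one sees by differentiating this kernel twice. In particular
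\begin{equation}\label{K}
|KG|\le\delta^2|G|,\qquad \|KG\|_\infty\le\delta^2\|G\|_\infty,\qquad\|(KG)'\|_\infty\le\delta\|G\|_\infty .
\end{equation}
For $0\le\theta\le1$ put $M_\theta=\theta+(1-\theta)M$, and let $Y_\theta$ be a centered Gaussian element of $H$ with covariance $(1-M_\theta^2)\Gamma$. Define
\[
\bar F(X)=E\,F(MX+Y_0),\qquad Z(X)=K\int_0^1E\,\nabla F(M_\theta X+Y_\theta)\,d\theta .
\]

\medskip
{\bf Part (a).} Let $X$ have law $\mu$ and be independent of $Y_\theta$. Then $X^\theta=M_\theta X+Y_\theta$ has law $\mu$, and its covariance with $X$ is $M_\theta\Gamma$. The Gaussian interpolation formula gives
\[
\frac d{d\theta}E[\phi(X)F(X^\theta)]=E\ip{\nabla\phi(X)}{K\nabla F(X^\theta)} .
\]
(Apply it to finitely many cosine modes and pass to the limit.) Integration over $\theta$ gives (a).

\medskip
{\bf Part (b).} For $s$ in a dyadic interval $I$ of length $\delta$,
\[
\nabla F(X)(s)=\int_I\nabla_xb(r\wedge s,r\vee s,X(s)-X(r))\,dr .
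\]
By (\ref{sup}), $\|\nabla F(X)\|_\infty\le C\delta\eps^{-2}$, and $\nabla F$ is Lipschitz on $H$ with constant $C\delta\eps^{-5/2}$. By Taylor's formula, $\nabla F$ and $\nabla\al$ are $C^1$ maps from $H$ to $L^1$. Since $K$ is bounded from $L^1$ to $L^\infty$, $Z$ is a $C^1$ map from $H$ to $L^\infty$. Now (\ref{K}) gives
\begin{equation}\label{Zsup}
\|Z\|_\infty\le C\delta^3\eps^{-2}\le C\eps^{29/32},
\end{equation}
and likewise $\|Z\|_{C^{3/4}}\le C\delta^{9/4}\eps^{-2}\le C\eps^{23/128}$ and $\|dZ\|\le C\delta^3\eps^{-5/2}\le C\eps^{13/32}$.

\medskip
{\bf Part (c).} The regularity of $q$ and its deterministic bounds follow from (\ref{sup}) and the preceding paragraph. The term $\beta-F$ was estimated in (\ref{far}). Two terms remain.

Write $\bar F=\sum_I\bar F_I$, with one term for each triangle of $N_\delta$. Under $\mu$, each coordinate of $(MX)'(s)$ is Gaussian with variance at most $1/(2\delta)$. So for $(r,s)\in D_I$ each coordinate of $MX(s)-MX(r)$ has variance at most $(s-r)^2/(2\delta)\le(s-r)/2$. Since $MX+Y_0$ has law $\mu$, each coordinate of $Y_0(s)-Y_0(r)$ has variance at least $(s-r)/2$. Thus
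\[
\bar F_I(X)=\int_{D_I}\bar b(r,s,MX(s)-MX(r))\,dr\,ds,
\]
where $\bar b$ is the convolution of $b$ with a Gaussian density of variance at least $(s-r)/2$. It is even in $x$, and (\ref{four}) gives
\begin{equation}\label{bbar}
\|\nabla_x^2\bar b(r,s,\cdot)\|_\infty\le C\eps(\eps+s-r)^{-7/2}.
\end{equation}
It follows that
\[
\bar F_I(X)-\bar F_I(0)\prec\delta\int_0^\delta\frac{u^2}{\delta}\,\frac{\eps\,du}{(\eps+u)^{7/2}}\le C\eps^{1/2}.
\]
The variable $\bar F_I$ depends only on the increments of $X$ within distance $\delta$ of $I$. Hence, by (\ref{MZ}), $\bar F-\mu(\bar F)\prec(\eps/\delta)^{1/2}\le\eps^{1/64}$.

The last term is
\[
\ip{\nabla\al}{Z}=\int_Dw(r,s)\,\nabla U(X(s)-X(r))\cdot(Z(s)-Z(r))\,dr\,ds .
\]
By (\ref{fargrad}) and (\ref{Zsup}), the integral over $D\setminus N_{\delta'}$ is $\prec\eps^{29/32-7/8}=\eps^{1/32}$. The integral over one triangle of $N_{\delta'}$ is bounded by $C(\delta')^2\eps^{-2}\eps^{29/32}$. Now $Z(X)(s)$ depends only on the increments of $X$ within distance $3\delta$ of $s$. So (\ref{MZ}) applies to these $1/\delta'$ integrals, and their centered sum is
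\[
\prec(\delta')^{3/2}\eps^{-2}\eps^{29/32}\le C\eps^{1/32}.
\]

\medskip
{\bf Part (d).} The function $F$ is a sum of independent terms $F_I$, and $|F_I|\le C\delta^2\eps^{-3/2}\le C\eps^{7/16}$. Thus $|\lambda F_I|\le C$. On a bounded set $e^x\le1+x+Cx^2$, so (\ref{far}) gives $\mu(e^{\pm2\lambda(F-\mu(F))})\le e^{C\lambda^2}$. By Jensen's inequality the same holds for $\bar F$, which has the same mean. The Cauchy--Schwarz inequality finishes the proof. \qed

\section{The change of variables}

Put $\kappa=1/200$, $v_\tau=-gZ_\tau$ and $\rho_\tau=-g(q_\tau-\nu_\tau(q_\tau))$. Part (a) of Proposition \ref{key}, applied to $\phi e^{-g\al_\tau}$, says that
\[
\nu_\tau(\beta_\tau\phi)=\nu_\tau(\ip{\nabla\phi}{Z_\tau}+q_\tau\phi).
\]
In particular $\nu_\tau(\beta_\tau)=\nu_\tau(q_\tau)$, and so
\begin{equation}\label{cont}
\frac d{d\tau}\nu_\tau(\phi)=\nu_\tau(\ip{v_\tau}{\nabla\phi}+\rho_\tau\phi),\qquad\phi\in C_b^1 .
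\end{equation}

Let $T_\tau$ be the flow defined by $\partial_\tau T_\tau=v_\tau\circ T_\tau$, $T_0={\rm id}$. By part (b) and Gronwall's inequality, $dT_\tau$ and its inverse are bounded uniformly in $\tau$. Moreover $T_\tau$, $T_\tau^{-1}$ and $dT_\tau$ converge uniformly on $H$. The limit $T=T_\infty$ is therefore a bi-Lipschitz $C^1$ diffeomorphism, and
\begin{equation}\label{Tconv}
\|T_\tau Y-T_uY\|_{C^{3/4}}+\|dT_\tau(Y)-dT_u(Y)\|\le Ce^{-\kappa u},\qquad u\le\tau\le\infty .
\end{equation}
Let $R_0=\log(d\nu_0/d\mu)$, which is bounded, and define
\[
R_\tau=R_0+\int_0^\tau\rho_u\circ T_u\,du,\qquad m_\tau=e^{R_\tau}\mu .
\]

\begin{lemma}\label{flow}
The image of $m_\tau$ under $T_\tau$ is $\nu_\tau$. The image of $\mu$ under $T_\tau$ has a density $G_\tau$ with $\|G_\tau\|_{L^2(\mu)}\le\exp(C(1+\tau)^4)$.
\end{lemma}

\pf Fix $\tau$ and $\phi\in C^1_b$. For $u\le\tau$ define $\phi_u\in C_b^1$ by $\phi_u\circ T_u=e^{R_\tau-R_u}\phi\circ T_\tau$. Then $\partial_u\phi_u+\ip{v_u}{\nabla\phi_u}+\rho_u\phi_u=0$, so $\nu_u(\phi_u)$ is constant in $u$ by (\ref{cont}). Comparing $u=0$ with $u=\tau$ proves the first claim.

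For the second we use an argument of Cruzeiro \cite{Cr}. By part (a), (\ref{cont}) remains true when $\nu_\tau$ is replaced by $\mu$ and $\rho_\tau$ by $\tilde\rho_\tau=g(F_\tau-\bar F_\tau)$. The first paragraph then shows that $G_\tau\circ T_\tau=\exp(-\int_0^\tau\tilde\rho_u\circ T_u\,du)$. Apply Jensen's inequality to the probability measure $(1+u)^{-2}du$ on $[0,\infty)$. This gives
\[
\mu(G_\tau^2)=\mu(G_\tau\circ T_\tau)\le1+\int_0^\tau\mu\big(G_u\,e^{-(1+u)^2\tilde\rho_u}\big)\frac{du}{(1+u)^2}.
\]
By Cauchy--Schwarz and part (d), the finite number $x=\sup_{u\le\tau}\|G_u\|_{L^2(\mu)}$ satisfies $x^2\le1+x\exp(C(1+\tau)^4)$. \qed

Part (c) and Markov's inequality with $p=(2+\tau)^5$ show that, for $C$ large,
\[
\mu\big(|q_\tau-\mu(q_\tau)|>Ce^{-\kappa\tau}\big)\le e^{-(2+\tau)^5}.
\]
By Lemmas \ref{dens} and \ref{flow}, this event has probability at most $Ce^{-\tau^3}$ under both $\nu_\tau$ and $G_\tau\mu$. Since $|q_\tau|\le Ce^{C\tau}$, we also get $|\nu_\tau(q_\tau)-\mu(q_\tau)|\le Ce^{-\kappa\tau}$. So there is a constant $C_0$ such that
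\begin{equation}\label{bad}
\mu(B_\tau)+m_\tau(B_\tau)\le Ce^{-\tau^3},\qquad\text{where }B_\tau=\{|\rho_\tau\circ T_\tau|>C_0e^{-\kappa\tau}\}.
\end{equation}

\medskip
\noindent{\bf Proof of Theorem \ref{map}:} By (\ref{bad}), both $\partial_\tau R_\tau$ and $\partial_\tau e^{R_\tau}$ have norm at most $Ce^{-\kappa\tau}$ in $L^1(\mu)$. Hence $R_\tau$ converges almost surely to a finite limit $R_\infty$, and $m_\tau$ converges in total variation to the probability measure $m=m_\infty=e^{R_\infty}\mu$. Let $\nu_\infty$ be the image of $m$ under $T$. By (\ref{Tconv}), if $\phi$ is 1-Lipschitz and bounded by 1, then
\begin{equation}\label{rate}
|\nu_\tau(\phi)-\nu_\infty(\phi)|\le Ce^{-\kappa\tau}.
\end{equation}

This holds for every family (\ref{family}). Given two mollifiers $f$ and $\tilde f$, take $w_\tau=1$ and $f^\tau=\cos^2(\pi\tau/2)f+\sin^2(\pi\tau/2)\tilde f$. Letting $\tau$ run through the even and the odd integers, we see that $f$ and $\tilde f$ give the same limit. Call it $\nu$.

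Next fix $n\ge2$, put $\tau_n=n\log2$, and take $f^\tau=f$. Let $w_\tau=1$ outside $N_{2^{-n}}$, and on $N_{2^{-n}}$ let $w_\tau$ decrease smoothly from 1 to 0 during $[\tau_n-1,\tau_n]$. This family satisfies our assumptions uniformly in $n$. By Lemma \ref{mom}, its $\al_\tau$ converges in $L^2(\mu)$ to the ILT of $D\setminus N_{2^{-n}}$, so its limit measure is $\nu^{(n)}$. It agrees with the basic family at $\tau=\tau_n-1$. Applying (\ref{rate}) to both families gives $|\nu^{(n)}(\phi)-\nu(\phi)|\le C2^{-\kappa n}$. \qed

From now on $w_\tau=1$. We record two more consequences of (\ref{bad}). For a Borel set $A$ we have $\partial_\tau m_\tau(A)\le C_0e^{-\kappa\tau}m_\tau(A)+Ce^{C\tau-\tau^3}$, and therefore
\begin{equation}\label{gron}
m_\tau(A)\le Cm_u(A)+Ce^{-u^2},\qquad u\le\tau\le\infty .
\end{equation}
Also, for each $\gamma<1/2$,
\begin{equation}\label{tail}
\nu_\tau(\|X\|_{C^\gamma}>x)\le C_\gamma e^{-x},\qquad x\ge0,\quad\tau\le\infty .
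\end{equation}
For $\tau\le\sqrt x$ this follows from Lemma \ref{dens} and the Gaussian tail of $\|X\|_{C^\gamma}$ under $\mu$. For larger $\tau$, apply (\ref{Tconv}) and (\ref{gron}) with $u=\sqrt x$.

\section{Completing the proof of Theorem \ref{main}}

Composition with $T_\tau$ is a bijection of $C_b^1$ for every $\tau\le\infty$. It turns $\int|\nabla\phi|^2d\nu_\tau$ into
\[
\cE_\tau(\psi)=\int|a_\tau\nabla\psi|^2e^{R_\tau}d\mu,\qquad a_\tau=(dT_\tau^*)^{-1}.
\]
The operators $a_\tau$ and their inverses are uniformly bounded, and $a_\tau\to a_\infty$ uniformly. For $\tau<\infty$ the function $R_\tau$ is bounded. The domain of $\cE_\tau$ is then the Gaussian Sobolev space $H^1(\mu)$, the closure of $C_b^1$ for $\int(\psi^2+|\nabla\psi|^2)d\mu$.

The $R_\tau$ need not be uniformly bounded, but they are dominated by a Sobolev function. Put
\[
\Lambda_n=\int_0^ne^{\kappa\tau}\big(|\rho_\tau\circ T_\tau|-C_0e^{-\kappa\tau}\big)_+^2\,d\tau\in C_b^1 .
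\]
The integrand and its gradient are bounded by $Ce^{C\tau}1_{B_\tau}$. By (\ref{bad}) and (\ref{gron}), $(\mu+m)(B_\tau)\le Ce^{-\tau^2}$. So $\Lambda_n$ and $\nabla\Lambda_n$ converge in $L^2(\mu+m)$, to $\Lambda$ and $\nabla\Lambda$ say. Since $y\le e^{-\kappa\tau}+e^{\kappa\tau}y^2$, we have
\[
|R_\tau|\le C+\Lambda\qquad\text{for all }\tau\le\infty .
\]
Let $\chi$ be smooth, with values in $[0,1]$, equal to 1 on $[0,1]$ and to 0 on $[2,\infty)$. Put $\chi_N=\chi(\Lambda/N)$. Then $\chi_N$ and $\nabla\chi_N$ vanish outside $\{\Lambda\le2N\}$, and on this set all the $m_\tau$ are uniformly comparable to $\mu$. Moreover, as $N\to\infty$,
\begin{equation}\label{cut}
\chi_N\to1\ \text{ almost surely},\qquad\nabla\chi_N\to0\ \text{ in }L^2(\mu+m).
\end{equation}
The next lemma is the main step toward convergence of the forms in the sense of Mosco \cite{Mosco}.

\begin{lemma}\label{forms}
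1. $\cE_\infty$ is closable in $L^2(m)$. Let $\cD$ be the domain of its closure.

2. Let $\tau_n\to\infty$, and let $\psi_n\in H^1(\mu)$ satisfy $|\psi_n|\le1$ and $\sup_n\cE_{\tau_n}(\psi_n)<\infty$. If $\psi_n\to\psi$ weakly in $L^2(\mu)$, then $\psi\in\cD$ and $\cE_\infty(\psi)\le\liminf\cE_{\tau_n}(\psi_n)$.

3. If $\psi\in\cD$ and $\cE_\infty(\psi)=0$, then $\psi$ is constant.
\end{lemma}

\pf Suppose that $\psi_n\in C_b^1$, with $\psi_n\to0$ and $\nabla\psi_n\to G$ in $L^2(m)$. Then $\chi_N\psi_n\to0$ in $L^2(\mu)$ and $\nabla(\chi_N\psi_n)\to\chi_NG$ in $L^1(\mu)$. Gaussian integration by parts gives $\chi_NG=0$ for every $N$. This proves (1).

In (2), the sequence $\chi_N\psi_n$ is bounded in $H^1(\mu)$, so it converges weakly there to $\chi_N\psi$. Choose uniformly bounded $\phi_k\in C_b^1$ which converge to $\chi_N\psi$ in $H^1(\mu)$. The functions $\chi_{2N}\phi_k$ belong to $\cD$, as is seen by replacing $\Lambda$ with $\Lambda_n$. They converge to $\chi_N\psi$ in $H^1(\mu)$, and they and their gradients vanish outside $\{\Lambda\le4N\}$. Hence $\chi_N\psi\in\cD$, with the same gradient as in $H^1(\mu)$.

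On $\{\Lambda\le2N\}$ the multipliers $e^{R_\tau/2}a_\tau$ converge boundedly and almost surely. Weak lower semicontinuity of the $L^2(\mu)$ norm therefore gives
\[
\cE_\infty(\chi_N\psi)^{1/2}\le\liminf_n\cE_{\tau_n}(\chi_N\psi_n)^{1/2}\le\liminf_n\cE_{\tau_n}(\psi_n)^{1/2}+\cE_\infty(\chi_N)^{1/2}.
\]
Let $N\to\infty$. By (\ref{cut}), and because the form is closed, we obtain (2).

In (3) we may assume by truncation that $|\psi|\le1$. Approximating $\psi$ by uniformly bounded functions in $C_b^1$, we find that $\chi_N\psi\in H^1(\mu)$ with gradient $\psi\nabla\chi_N$. The Gaussian Poincar\'e inequality gives ${\rm Var}_\mu(\chi_N\psi)\le C\mu(|\nabla\chi_N|^2)$, which tends to zero. \qed

We turn to the resolvents. Let $|\phi|\le1$, and let $\psi_\tau$ minimize
\[
J_\tau(\psi)=\cE_\tau(\psi)+m_\tau((\psi-\phi)^2).
\]
Thus $\psi_\tau$ is the resolvent at 1 applied to $\phi$, and $|\psi_\tau|\le1$. For $\psi\in C_b^1$ we have $J_\tau(\psi)\to J_\infty(\psi)$, so $\limsup J_\tau(\psi_\tau)\le J_\infty(\psi_\infty)$. Suppose that $\psi_\tau\to\psi$ weakly along a sequence. By Lemma \ref{forms} and the convergence of $m_\tau$ in total variation, each of the two terms of $J_\infty(\psi)$ is at most the lower limit of the corresponding term of $J_\tau(\psi_\tau)$. It follows that $\psi=\psi_\infty$ and that both terms converge. Hence $\psi_\tau\to\psi_\infty$ in $L^2(m)$.

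Identify each $L^2(\nu_\tau)$ with $L^2(\mu)$ by the unitary map
\[
I_\tau\phi=e^{R_\tau/2}\,\phi\circ T_\tau .
\]
Since $e^{R_\tau/2}$ converges in $L^2(\mu)$, we have shown that the resolvents converge strongly on a dense set, and hence everywhere. The semigroups are continuous functions of these self-adjoint contractions, so they converge strongly too. So does multiplication by $\phi\circ T_\tau$ when $\phi$ is bounded and continuous. By the Markov property, the finite dimensional distributions of $X^\tau$ converge to those of the stationary process $X$ associated with the limiting form. This process is ergodic by part 3 of Lemma \ref{forms}. It is determined by $\nu$, so it does not depend on $f$.

It remains to prove tightness. We use the forward-backward decomposition of Lyons and Zheng \cite{LZ}. Write (\ref{spde}) on $[t',t]$ for $X^\tau$ and for its time reversal, and subtract. The drifts cancel, leaving two Brownian increments. Thus, for test functions and then for all $h\in H$,
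\[
\|\ip{X^\tau_t-X^\tau_{t'}}{h}\|_{L^p}\le C_p|h|\,|t-t'|^{1/2}.
\]
For $|t-t'|\le1$, compare $X^\tau_t(s)$ with its average over an interval of length $|t-t'|^{1/2}$ containing $s$, and do the same at time $t'$. With (\ref{tail}) this gives
\[
\|X^\tau_t(s)-X^\tau_{t'}(s')\|_{L^p}\le C_{p,\gamma}\big(|t-t'|^{1/2}+|s-s'|\big)^\gamma,\qquad\gamma<1/2 .
\]
Kolmogorov's criterion now gives tightness, and Theorem \ref{main} is proved. \qed

\section{The derivative of ILT along the motion}

We now prove Theorem \ref{force}. Fix a test function $h$, on which constants may depend.

The first task is to identify the noise. Let $L_\tau$ be the generator on $L^2(\nu_\tau)$, $\tau\le\infty$, and write $X^\infty=X$. Put $\phi(X)=\ip Xh$ and $\psi_\tau^\lambda=\lambda(\lambda-L_\tau)^{-1}\phi$. Consider the martingales
\[
M_t^{\tau,\lambda}=\psi^\lambda_\tau(X^\tau_t)-\psi^\lambda_\tau(X^\tau_0)-\lambda\int_0^t(\psi^\lambda_\tau-\phi)(X^\tau_u)\,du .
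\]
Since $\phi$ is in the form domain, they converge in $L^2$ as $\lambda\to\infty$ to a martingale $M^\tau$. For $\tau<\infty$ this is the term $\sqrt2\,W(h)$ of (\ref{spde}). The error $E(M^\tau_t-M_t^{\tau,\lambda})^2$ is $2t$ times the energy of $\phi-\psi^\lambda_\tau$, that is,
\begin{equation}\label{err}
2t\Big(|h|^2-\lambda\,\nu_\tau\big((\phi-\psi^\lambda_\tau)(2\phi-\psi^\lambda_\tau)\big)\Big).
\end{equation}

By (\ref{tail}), $I_\tau\phi\to I_\infty\phi$ in $L^2(\mu)$, and so $I_\tau\psi^\lambda_\tau\to I_\infty\psi^\lambda_\infty$. This has two consequences. First, (\ref{err}) converges to its value at $\tau=\infty$. Second, for large $\tau$ the functions $\psi^\lambda_\tau$ can be approximated in $L^2(\nu_\tau)$ by one bounded continuous function. So by Theorem \ref{main} the pair $(X^\tau,M^{\tau,\lambda})$ converges in law, the second component in the sense of finite dimensional distributions. Letting $\lambda\to\infty$, the same holds for $(X^\tau,M^\tau)$.

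Therefore $M^\infty$ is a Brownian motion with variance $2|h|^2t$. It is a martingale in the filtration of $X$ and is linear in $h$. So $W(h)=M^\infty/\sqrt2$ defines a cylindrical Wiener process in that filtration. Define $A_t(h)$ by (\ref{limeq}). The last assertion of Theorem \ref{force} then follows from (\ref{spde}), and only (\ref{A}) is left to prove.

For this we need to know that the ILT is H\"older continuous in the direction $h$, with an exponent greater than $1/3$.

\begin{lemma}\label{shift}
For $x,y\in[-1,1]$, $p<\infty$, $\tau<\infty$ and all $\tau'\le\infty$,
\[
\|\beta_\tau(X+xh)-\beta_\tau(X+yh)\|_{L^p(\nu_{\tau'})}\le C_p\,e^{-3\tau/100}|x-y|^{39/100}.
\]
\end{lemma}

\pf Call the difference $G$, and assume $x\ne y$. On a square of side $\ell$ the Fourier transform of its kernel is bounded by $C(\eps|k|^2)^{1/25}(|x-y||k|\ell)^{2/5}$. Apply Lemma \ref{mom} with $\theta=6/25$, and then (\ref{MZ}). The centered contribution of the squares of side $\ell$ is $\prec\ell^{4/25}z$, where $z=\eps^{1/25}|x-y|^{2/5}$. This is summable in $\ell$. To compute the mean we convolve $b$ with a Gaussian density of variance $s-r$. The result is even and satisfies (\ref{bbar}), so
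\[
|\mu(G)|\le C|x-y|\int_0^1\frac{\eps u^2\,du}{(\eps+u)^{7/2}}\le Cz .
\]
Thus $G\prec z$.

Put $u=2+\tau+\log(2/|x-y|)$ and $u'=3u/\kappa$. Then $z\ge e^{-u}$, while $|G|$ and the Lipschitz constant of $G$ are at most $Ce^{2u}$. Markov's inequality with exponent $u^5$ and Lemma \ref{dens} give
\[
\nu_{\tau'}(|G|>Cze^{u/100})\le Ce^{-u^2}
\]
for $\tau'\le u'$. For $\tau'>u'$, (\ref{Tconv}) shows that $|G\circ T_{\tau'}-G\circ T_{u'}|\le Cz$. So (\ref{gron}) gives the same bound with larger constants. As $|G|\le Ce^{2u}$, we conclude that $\|G\|_{L^p(\nu_{\tau'})}\le C_pze^{u/100}$. \qed

Integrating in $\tau$, we see that for fixed $\eta$ the quotients
\[
Q_{\tau,\eta}(X)=\frac{\al_\tau(X+\eta h)-\al_\tau(X-\eta h)}{2\eta}
\]
converge in $L^2(\nu)$ to a limit $Q_{\infty,\eta}$. The alternating family of Section 5 shows that this limit does not depend on $f$. We also have
\begin{equation}\label{Qapp}
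\|Q_{\tau,\eta}-Q_{u,\eta}\|_{L^2(\nu_\tau)}\le C_\eta e^{-3u/100},\qquad u\le\tau\le\infty .
\end{equation}

Now fix $\tau<\infty$ and put
\[
S_X(x)=g\big(\al_\tau(X+xh)-\al_\tau(X)\big)-x\ip X{\Delta h}+\tfrac12x^2|h'|^2 .
\]
The Cameron--Martin formula says that
\begin{equation}\label{CM}
\nu_\tau(\psi)=\int\psi(X+xh)\,e^{-S_X(x)}\,\nu_\tau(dX).
\end{equation}
Let $\sigma=\sup_{|x|\le\eta}|S_X(x)|$. By Lemma \ref{shift} and (\ref{tail}), $S_X(x)-S_X(y)$ has norm at most $C|x-y|^{39/100}$ in $L^6(\nu_\tau)$. Dyadic chaining then gives
\begin{equation}\label{sig}
\|\sigma\|_{L^6(\nu_\tau)}\le C\eta^{39/100}.
\end{equation}

Define
\[
c_X(x)=\frac2{e^{S_X(x)}+e^{S_X(x+\eta)}}
\]
if the oscillation of $S_X$ on $[x,x+\eta]$ is at most 1, and $c_X(x)=0$ otherwise. Put
\[
\omega(X)=\frac1\eta\int_0^\eta c_X(-x)\,dx,\qquad V(X)=\frac{c_X(-\eta)-c_X(0)}\eta .
\]
We claim that
\begin{equation}\label{cubic}
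|\omega-1|\le C\sigma,\qquad\Big|V-\frac{S_X(\eta)-S_X(-\eta)}{2\eta}\Big|\le\frac{C\sigma^3}\eta .
\end{equation}
For $\sigma>1/2$ this holds because $0\le c_X\le e$ on $[-\eta,0]$. For $\sigma\le1/2$ the first bound is clear, and the second follows from
\[
\frac2{1+e^y}=1-\frac y2+O(|y|^3).
\]
The absence of a quadratic term here is the reason for the symmetric quotient in (\ref{A}), as it is for the symmetric integral of Russo and Vallois \cite{RV}.

Write $\partial_h\psi=\ip{\nabla\psi}h$. Since $c_{X+xh}(-x)=e^{S_X(x)}c_X(0)$, two applications of (\ref{CM}) give, for $\psi\in C_b^1$,
\[
\nu_\tau(\omega\,\partial_h\psi)=\frac1\eta\int c_X(0)\big(\psi(X+\eta h)-\psi(X)\big)\,\nu_\tau(dX)=\nu_\tau(V\psi).
\]
Differentiating (\ref{CM}) gives $\nu_\tau(\partial_h\psi)=\nu_\tau(S_X'(0)\psi)$. So the function $\Xi=V-S'_X(0)$ satisfies
\[
|\nu_\tau(\Xi\psi)|=|\nu_\tau((\omega-1)\partial_h\psi)|\le C\|\sigma\|_{L^2(\nu_\tau)}\,\nu_\tau(|\nabla\psi|^2)^{1/2}.
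\]
For a reversible process, the spectral theorem turns such a bound into
\[
E\Big(\int_0^t\Xi(X^\tau_u)\,du\Big)^2\le Ct\,\|\sigma\|^2_{L^2(\nu_\tau)},
\]
as in Kipnis and Varadhan \cite{KV}. On the other hand,
\[
\frac{S_X(\eta)-S_X(-\eta)}{2\eta}-S'_X(0)=g\,(Q_{\tau,\eta}-\partial_h\al_\tau).
\]
Combining these with (\ref{sig}) and (\ref{cubic}), we obtain
\[
\Big\|\int_0^t(Q_{\tau,\eta}-\partial_h\al_\tau)(X^\tau_u)\,du\Big\|_{L^2}\le C(1+t)\,\eta^{17/100},
\]
uniformly in $\tau$. By (\ref{Qapp}), the $Q_{\tau,\eta}$ can be approximated by one bounded continuous function. The joint convergence proved above therefore shows that this integral converges in law to $\int_0^tQ_{\infty,\eta}(X_u)\,du-A_t(h)$. By Fatou's lemma the limit satisfies the same bound. Letting $\eta\to0$ gives (\ref{A}), and Theorem \ref{force} is proved. \qed

\end{document}
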